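# Infinitely many non-BPS monopoles of every magnetic charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Higgs self-coupling $\lambda>0$ and every integer $k$, the $SU(2)$ Yang–Mills–Higgs equations on $\mathbb R^3$ have infinitely many smooth finite-energy solutions of magnetic charge $k$. This extends Taubes' 1985 theorem from $\lambda=0$ to all positive couplings. We also obtain Julia–Zee dyons of every nonzero magnetic charge, and a nontrivial electroweak solution with the symmetry of the sphaleron at every mixing angle $0<\theta_W<\pi/2$.

## 1. Introduction

Identify $\mathfrak{su}(2)$ with $(\mathbb R^3,\times)$. For a connection $A$ and a Higgs field $\Phi:\mathbb R^3\to\mathbb R^3$, write
$$D_i=\partial_i+A_i\times{},\qquad F_{ij}=\partial_iA_j-\partial_jA_i+A_i\times A_j,\qquad \Delta_A=D_iD_i .$$
With $|F|^2=\sum_{i<j}|F_{ij}|^2$, the Yang–Mills–Higgs energy is
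$$E(A,\Phi)=\int_{\mathbb R^3}|F|^2+|D\Phi|^2+\frac\lambda4(1-|\Phi|^2)^2 .$$
Its Euler–Lagrange equations are
$$D_iF_{ij}=\Phi\times D_j\Phi,\qquad \Delta_A\Phi=\tfrac\lambda2(|\Phi|^2-1)\Phi. \tag{1}$$
The *magnetic charge* of a finite-energy solution is the degree of $\Phi/|\Phi|$ on a large sphere.

### Previous results

For $\lambda=0$, the BPS limit, there are monopoles of every charge [JT]. Taubes [T] proved that each charge sector contains infinitely many non-minimal solutions.

For $\lambda>0$ there is no first-order reduction, and like monopoles are expected to repel. The known results are surveyed in [CFL, §1.2].

- Spherically symmetric solutions of charge $\pm1$ exist, by Tyupkin–Fateev–Shvarts [TFS], Plohr and Dostoglou. Spherical symmetry excludes higher charge [WG].
- Groisser extended part of Taubes' min-max theory to small $\lambda$. Sibner and Talvacchia [ST] found one nontrivial solution of charge $0$ for every $\lambda>0$.
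- Cheng, Fadel and Lara [CFL] recently obtained a nontrivial solution for every $\lambda>0$ by another method, with no information on its charge.

To my knowledge, for general $\lambda>0$ no solution of charge $|k|\ge2$ had been proved to exist, and no sector was known to contain infinitely many solutions. Numerically, Kleihaus, Kunz and Tchrakian [KKT] found axially symmetric multimonopoles. Kleihaus, Kunz and Shnir [KKS] found monopole–antimonopole chains and vortex rings, labelled by a polar winding number $m\le6$ and an azimuthal winding number $n\le6$.

### New results

Section 3 defines the class $\mathcal C_n$ of finite-energy axially symmetric pairs with azimuthal winding $n\geq1$, and the polar winding number $m(X)\in\mathbb Z$ of $X\in\mathcal C_n$. These are the winding numbers of [KKS]. Put
$$e_n(m)=\inf\{E(X):X\in\mathcal C_n,\ m(X)=m\}.$$

**Theorem 1.** *Let $\lambda>0$ and $n\ge1$.*

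1. *For every $m\in\mathbb Z$, the infimum $e_n(m)$ is attained by a smooth solution of (1). Its charge is $\pm n$ if $m$ is odd and $0$ if $m$ is even.*
2. *$e_n(m_1+m_2)<e_n(m_1)+e_n(m_2)$ whenever $m_1,m_2\ne0$.*
3. *$e_n(m)\to\infty$ as $|m|\to\infty$.*

*Consequently, for every $\lambda>0$ and $k\in\mathbb Z$, there is a sequence of smooth finite-energy solutions of (1) with charge $k$ and energies tending to infinity.*

Dyons carry an additional electric potential $\Psi:\mathbb R^3\to\mathbb R^3$. They are critical points of $\mathcal L=E-\int(|D\Psi|^2+|\Phi\times\Psi|^2)$, so they solve
$$\begin{aligned}D_iF_{ij}&=\Phi\times D_j\Phi-\Psi\times D_j\Psi,\\ \Delta_A\Phi&=\tfrac\lambda2(|\Phi|^2-1)\Phi+\Psi\times(\Psi\times\Phi),\\ \Delta_A\Psi&=\Phi\times(\Psi\times\Phi).\end{aligned}\tag{2}$$
Their energy is $E+\int(|D\Psi|^2+|\Phi\times\Psi|^2)$. Their electric charge is $Q=\frac1{4\pi}\int D\Phi\cdot D\Psi$, the normalized flux of $\Phi\cdot D\Psi$ at infinity. For $\lambda>0$, Schechter and Weder [SW] proved existence in the spherically symmetric case of unit magnetic charge. Higher charges were found numerically [HKK].

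**Theorem 2.** *For all $\lambda>0$, $k\in\mathbb Z\setminus\{0\}$ and $0<\omega<1$, system (2) has a smooth finite-energy solution with magnetic charge $k$, electric charge $Q>0$, and $|\Psi-\omega\Phi|\to0$ at infinity.*

The electroweak result is Theorem 3 in Section 8. We do not claim uniqueness of minimizers, and we do not determine the shape of their zero sets.

### Method

We follow the scheme that Benci and Fortunato [BF] devised for vortices of the abelian Klein–Gordon–Maxwell system. Axial symmetry with a prescribed winding is a natural constraint, and it leaves translation along the axis as the only loss of compactness. The electric potential is removed by solving Gauss's law.

Their argument yields one nonzero limit. To keep the winding number $m$ in the limit, we need a strict binding inequality in the sense of Lions [L]. As in [T], it expresses an attraction. The main new step is Proposition 5.1: in suitable complex variables, the *product* of two distant solutions has less energy than the two together. The sign comes from a maximum principle for the azimuthal component of the connection. The product ansatz itself is familiar from Abrikosov vortices.

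## 2. Equivariant gauges

In this section $K\subset O(\ell)$ is a closed subgroup with an Ad-invariant inner product on its Lie algebra, $\Phi$ is $\mathbb R^\ell$-valued, and $D=d+A$. Until Section 8 we use only $K=O(3)$, identifying $v\in\mathbb R^3$ with the matrix $v\times{}$.

Pairs $X=(A,\Phi)$ are of class $H^1_{loc}$. Gauge transformations are $H^2_{loc}$, hence continuous, maps into the identity component of $K$. They act by
$$g\cdot(A,\Phi)=(gAg^{-1}-dg\,g^{-1},\ g\Phi).$$

We use Kato's inequality $|d|\Phi||\le|D\Phi|$ and two theorems of Uhlenbeck [U]; see [W, Theorems B and A′].

**(U1)** There are $\varepsilon,C>0$ such that a connection on a unit ball with $\|F\|_{L^2}\le\varepsilon$ is $H^2$-gauge equivalent to one with $d^*A=0$ and $\|A\|_{H^1}\le C\|F\|_{L^2}$. After rescaling, this applies to balls of radius $\delta$ when $\delta\|F\|_{L^2}^2\le\varepsilon^2$.

**(U2)** A sequence of connections on $\mathbb R^3$ with curvatures bounded in $L^2$ has a subsequence that converges weakly in $H^1_{loc}$ after gauge transformations.

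Let $\Gamma\subset O(3)$ be a closed subgroup and $\rho:\Gamma\to K$ a continuous homomorphism. A pair is *equivariant* if
$$\Phi(\gamma x)=\rho(\gamma)\Phi(x),\qquad\gamma^*A=\rho(\gamma)A\rho(\gamma)^{-1}\qquad(\gamma\in\Gamma).$$
A gauge transformation is *admissible* if $g(0)=1$ and $g(\gamma x)=\rho(\gamma)g(x)\rho(\gamma)^{-1}$. Admissible transformations preserve equivariance.

The first variation of an invariant functional at an equivariant pair is unchanged when the test variation is averaged over $\Gamma$. So it vanishes on all $C_c^\infty$ variations once it vanishes on the equivariant ones. This is Palais' principle of *symmetric criticality*.

The next lemma uses the classical averaging argument for conjugating nearby actions of a compact group.

**Lemma 2.1.** *Let $A$ be equivariant, let $\sigma$ be a gauge transformation with $\sigma(0)=1$, and put $A'=\sigma\cdot A$. Then there is a gauge transformation $h$ such that $h\sigma$ is admissible. If $\|A'\|_{H^1(B_R)}\le M(R)$ for all $R$, then $\|h\|_{H^2(B_R)}$ can be bounded in terms of $R$ and the function $M$. If $A'$ is smooth, so is $h$.*

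*Proof.* Set $c(\gamma,x)=\sigma(\gamma x)\rho(\gamma)\sigma(x)^{-1}$. Then
$$c(\gamma'\gamma,x)=c(\gamma',\gamma x)c(\gamma,x),\qquad c(\gamma,0)=\rho(\gamma),\qquad dc=cA'-(\gamma^*A')c.$$
The last identity bounds $c(\gamma,\cdot)$ first in $W^{1,6}(B_R)$ and then in $H^2(B_R)$, uniformly in $\gamma$. In particular these maps are uniformly Hölder on each ball. If $A'$ is smooth, all their derivatives are locally bounded uniformly in $\gamma$.

Fix an $O(3)$-equivariant diffeomorphism $\tau:\mathbb R^3\to B_2$ that is the identity on $B_1$ and satisfies $|\tau(y)|=2-1/|y|$ for large $|y|$. Put $\tau_t(x)=t\tau(x/t)$ and $\tau_0=0$. Then $\sup|\tau_t-\tau_s|\le C|t-s|$.

We can therefore choose $0=t_0<t_1<\dots\to\infty$, depending only on $M$, so that consecutive maps $c_i(\gamma,x)=c(\gamma,\tau_{t_i}x)$ are uniformly as close as we wish. Each $c_i$ satisfies the first two identities above. Also $c_0=\rho$, and $c_i=c$ on $B_{t_i}$.

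Let $\mathrm{pr}$ be the nearest-point projection onto $K$ in the space of matrices. It is smooth near $K$ and commutes with left and right multiplication by $K$. Using normalized Haar measure, define
$$h_i(x)=\mathrm{pr}\int_\Gamma c_i(\gamma,x)^{-1}c_{i+1}(\gamma,x)\,d\gamma .$$
The cocycle identity gives $h_i(\gamma x)=c_i(\gamma,x)h_i(x)c_{i+1}(\gamma,x)^{-1}$. Moreover $h_i=1$ for $|x|\le t_i$.

Thus $h=h_0h_1h_2\cdots$ is a locally finite product, and $h(\gamma x)=\rho(\gamma)h(x)c(\gamma,x)^{-1}$. This says that $h\sigma$ is admissible. The bounds and the smoothness follow from those of $c$, since $H^2(B_R)$ is an algebra and is stable under composition with smooth functions. ∎

**Corollary 2.2.** *A sequence of equivariant pairs with bounded energy has a subsequence that, after admissible gauge transformations, converges weakly in $H^1_{loc}$ to an equivariant pair. The fields $F$, $D\Phi$ and $1-|\Phi|^2$ converge weakly in $L^2$.*

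*Proof.* Apply (U2), normalize the gauge transformations by constants so that they equal $1$ at the origin, and apply Lemma 2.1. This bounds $A$ in $H^1_{loc}$. The potential term bounds $\Phi$ in $L^4_{loc}$, so $d\Phi=D\Phi-A\Phi$ is bounded in $L^2_{loc}$. The quadratic terms converge by Rellich's theorem. ∎

**Lemma 2.3.** *An equivariant finite-energy weak critical point of $E$ is smooth after an admissible gauge transformation, and $|F|$, $|DF|$, $|D\Phi|$, $1-|\Phi|^2$ tend to $0$ uniformly at infinity. The same holds for equivariant finite-energy weak solutions of (2) with $\Psi-\omega\Phi\in L^6$, and then also $|\Psi-\omega\Phi|\to0$.*

*Proof.* In a local gauge from (U1), the vector $V$ of all unknowns solves $\Delta V=\mathcal B(V,\partial V)+\mathcal P(V)$, where $\mathcal B$ is bilinear and $\mathcal P$ is a cubic polynomial. Starting from $V\in H^1$, interior estimates give $V\in W^{2,3/2}$, then $W^{2,p}$ for all $p<3$, then $W^{2,p}$ for all $p<\infty$, and then smoothness.

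Transition functions between these gauges relate smooth connections, so they are smooth. They define a smooth bundle over $\mathbb R^3$, which is trivial. Hence there is a global smooth gauge, and Lemma 2.1 makes it admissible.

On unit balls going to infinity, (U1) gives gauges in which $A\to0$ in $H^1$ and $V$ is bounded in $H^1$. The bootstrap bounds all derivatives of $V$ on the concentric half-balls. Therefore $|F|,|DF|\to0$. The other quantities are uniformly continuous and belong to $L^2$ or $L^6$, so they also tend to $0$. ∎

## 3. The polar winding number

Fix $\lambda>0$ and $n\ge1$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis, $(r,\theta,z)$ cylindrical coordinates, $R_\theta$ the rotation about the $z$-axis, and $S=\operatorname{diag}(1,-1,1)$. Let $\Gamma\cong O(2)$ be generated by the $R_\theta$ and $S$, with
$$\rho(R_\theta)=R_{n\theta},\qquad\rho(S)=S.$$
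Let $\mathcal C_n$ be the set of equivariant pairs of finite energy. In vector notation, the mirror condition on $A$ reads $S^*A=-SA$.

Let $\Pi=\{(r,0,z):r>0\}$. Identify $\operatorname{span}(\mathbf e_3,\mathbf e_1)$ with $\mathbb C$ by $\mathbf e_3\mapsto1$ and $\mathbf e_1\mapsto i$. Then $\mathbf e_2\times{}$ is multiplication by $i$. Fix a smooth cutoff $\eta:[0,\infty)\to[0,1]$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$.

### Continuous fields

A continuous field $\Sigma$ that is equivariant in the same way as $\Phi$ is $\mathbb C$-valued on $\overline\Pi$ and real on the axis. If its zero set is bounded, define $\operatorname{wind}\Sigma\in\mathbb Z$ as $1/\pi$ times the change of its argument along a large semicircle in $\overline\Pi$, from north to south.

This is the Brouwer degree of the planar extension $\Sigma(-r,z)=\overline{\Sigma(r,z)}$. So it is additive under complex products, and additive over disjoint balls centred on the axis that together contain all zeros.

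It is also invariant under admissible gauge transformations. On $\overline\Pi$ such a $g$ commutes with $S$ and satisfies $g(0)=1$, so by continuity it is a rotation about $\mathbf e_2$. On the axis it also commutes with every $R_\theta$, so it equals $1$ there. Thus $g=e^{i\xi}$ on $\overline\Pi$, with $\xi$ continuous and zero on the axis.

Suppose $\Sigma$ is smooth. On a large sphere write $\Sigma/|\Sigma|=R_{n\theta}\nu(\vartheta)$, where $\vartheta$ is the polar angle. The area form pulls back to $-n\,\nu_3'(\vartheta)\,d\vartheta\wedge d\theta$. Hence
$$\deg\frac{\Sigma}{|\Sigma|}=\frac n2\big(\nu_3(0)-\nu_3(\pi)\big)=\begin{cases}\pm n,&\operatorname{wind}\Sigma\text{ odd},\\0,&\operatorname{wind}\Sigma\text{ even}.\end{cases}\tag{3}$$

### Finite-energy fields

A finite-energy Higgs field need not be continuous. Call an equivariant $\Sigma\in H^1_{loc}$ a *regularization* of $(A,\Phi)\in\mathcal C_n$ if
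$$\|\Sigma-\Phi\|_{L^2}+\sup_x\|D\Sigma\|_{L^6(B_1(x))}<\infty. \tag{4}$$

**Lemma 3.1.** *Every $X\in\mathcal C_n$ with $E(X)\le\Lambda$ has a regularization for which the left side of (4) is at most $C(\Lambda)$. Every regularization is continuous and satisfies $|\Sigma|\to1$ at infinity. The integer*
$$m(X):=\operatorname{wind}\Sigma$$
*does not depend on the regularization.*

*Proof.* Let $\Sigma$ minimize the strictly convex functional $\int|D\Sigma|^2+|\Sigma-\Phi|^2$. It is equivariant by uniqueness, and it solves $\Delta_A\Sigma=\Sigma-\Phi$. Comparison with $\Phi$ shows that the minimum is at most $\Lambda$.

On any ball of a small radius $\delta(\Lambda)$, use the gauge of (U1). There $\Sigma$ is bounded in $L^6$ by Kato's inequality, and hence in $H^1$. It solves
$$\Delta\Sigma=-2A_i\times\partial_i\Sigma-A_i\times(A_i\times\Sigma)+\Sigma-\Phi .$$
The right side is bounded in $L^{3/2}$. So on a smaller ball $\partial\Sigma$ is bounded in $L^3$, and the right side is bounded in $L^2$. This gives an interior $H^2$ bound and proves (4) with a constant $C(\Lambda)$.

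Now let $\Sigma$ be any regularization. By the inequalities of Kato and Morrey, $|\Sigma|$ is uniformly continuous. Also $1-|\Sigma|\in L^2$, because $|1-|\Phi||\le|1-|\Phi|^2|$. Hence $|\Sigma|$ is bounded and tends to $1$. It follows that $d\Sigma\in L^6_{loc}$, so $\Sigma$ is continuous.

If $\Sigma'$ is another regularization, then $|\Sigma-\Sigma'|$ is uniformly continuous and in $L^2$. It therefore tends to $0$, and the windings agree. ∎

The number $m$ is invariant under admissible gauge transformations and axial translations. It is invariant under equivariant $C^\infty_c$ perturbations of $X$, since the same $\Sigma$ can be used. If $D\Phi$ is bounded, then $\Phi$ is its own regularization and $m(X)=\operatorname{wind}\Phi$. In particular, $E(X)=0$ implies $m(X)=0$.

Every integer $m$ occurs. Choose a smooth function $s(\vartheta)$ equal to $0$ near $0$ and to $\pi$ near $\pi$. The unit field $\nu=R_{n\theta}e^{ims(\vartheta)}$ is smooth away from the origin. Put
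$$\Phi=\eta(|x|)\nu,\qquad A=-\eta(|x|)\,\nu\times d\nu.$$
For $|x|\geq2$ we have $D\Phi=0$ and $F=O(|x|^{-2})$. So this pair lies in $\mathcal C_n$ and has winding $m$.

**Proposition 3.2 (splitting).** *Let $X_j\in\mathcal C_n$ have bounded energy. After passing to a subsequence, there are $N\geq0$ and $X^1,\dots,X^N\in\mathcal C_n$ with*
$$m(X_j)=\sum_{l=1}^Nm(X^l),\qquad\sum_{l=1}^NE(X^l)\le\liminf_jE(X_j).$$
*Each $X^l$ is a limit, as in Corollary 2.2, of axial translates of $X_j$.*

*Proof.* Take the regularizations $\Sigma_j$ of Lemma 3.1. The functions $|\Sigma_j|$ have a common modulus of continuity, and $1-|\Sigma_j|$ is bounded in $L^2$. Each zero is thus the centre of a ball of fixed radius on which $|\Sigma_j|\le\frac12$. So the zero set of $\Sigma_j$ is covered by a bounded number of unit balls. Being rotation invariant, it lies within a bounded distance of the axis.

Pass to a subsequence and merge balls whose mutual distances stay bounded. The zeros then lie in $N$ balls $B_{R_0}(p_j^l)$ centred on the axis, with $|p_j^l-p_j^{l'}|\to\infty$ for $l\ne l'$.

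For each $l$, translate $p_j^l$ to the origin and apply Corollary 2.2 to obtain $X^l$. The transformed fields $\Sigma_j$ are bounded in $W^{1,6}_{loc}$. A subsequence converges locally uniformly to some $\Sigma^l$, which is a regularization of $X^l$ by lower semicontinuity in (4).

Choose $R>R_0$ so that no $\Sigma^l$ vanishes on $\{|x|\ge R\}$. For large $j$ the balls $B_R(p_j^l)$ are disjoint, and the winding of $\Sigma_j$ along the semicircle of the $l$-th ball equals $m(X^l)$. Additivity gives the first formula. Lower semicontinuity of the energy on these disjoint balls, followed by $R\to\infty$, gives the second. ∎

## 4. Axially symmetric solutions

Let $X\in\mathcal C_n$ be a smooth solution of (1). On $\overline\Pi$, mirror symmetry makes $A_1,A_3$ parallel to $\mathbf e_2$ and makes $A_2$ take values in $\mathbb C$. Define a real 1-form $a$ and complex functions $\varphi,\psi$ on $\overline\Pi$ by
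$$A_1\,dr+A_3\,dz=a\,\mathbf e_2,\qquad\varphi=\Phi,\qquad\psi=1+\frac rnA_2 .$$
On the axis, $\varphi$ is real and $\psi=1$. The pair is recovered from
$$\Phi=R_{n\theta}\varphi,\qquad A=R_{n\theta}\big(a\,\mathbf e_2+n(\psi-1)\,d\theta\big). \tag{5}$$
This is the ansatz of Rebbi and Rossi [RR]. Conversely, any triple $(a,\varphi,\psi)$ defines through (5) an equivariant pair off the axis.

Put $\nabla=d+ia$ and
$$f=\partial_ra_z-\partial_za_r,\qquad w=1-|\varphi|^2,\qquad\bar\varphi\psi=\alpha+i\beta,$$
$$q=|\nabla\psi|^2+\beta^2,\qquad u=1-|\psi|^2,\qquad J=\operatorname{Im}(\bar\psi\nabla\psi).$$
Off the axis, the gauge transformation $R_{-n\theta}$ turns (5) into $(a\mathbf e_2+n\psi\,d\theta,\ \varphi)$. In an orthonormal frame, $F$ therefore has components $f\mathbf e_2$ and $n\nabla\psi/r$. The components of $D\Phi$ are $\nabla\varphi$ and $n\,\psi\times\varphi/r$, the latter of length $n|\beta|/r$. Hence
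$$E=2\pi\int_\Pi\Big(f^2+|\nabla\varphi|^2+\frac\lambda4w^2+\frac{n^2}{r^2}\,q\Big)\,r\,dr\,dz. \tag{6}$$
From now on, integrals over $\Pi$ are taken with respect to $dr\,dz$, and $\operatorname{div}$ is the planar divergence.

Varying $\psi$ in (6) gives $\nabla^*(r^{-1}\nabla\psi)+r^{-1}\beta\,i\varphi=0$. Taking the real inner product with $\psi$ yields
$$-\operatorname{div}(r^{-1}du)=2q/r . \tag{7}$$

Let $\mathcal Y$ be the space of locally Lipschitz functions $v$ on $\overline\Pi$ that vanish on the axis and have $\|v\|_{\mathcal Y}^2=\int_\Pi|dv|^2/r<\infty$. Hardy's inequality in the variable $r$ gives $\int_\Pi v^2/r^3\le\|v\|_{\mathcal Y}^2$. The cutoffs $\zeta_j=\eta(jr)(1-\eta(|x|/j))$ have compact support in $\Pi$ and satisfy $|d\zeta_j|\le C/r$. By dominated convergence,
$$\zeta_jv\to v\quad\text{in }\mathcal Y\qquad(v\in\mathcal Y). \tag{8}$$

**Lemma 4.1.** *We have $|\psi|\le1$ and $u\in\mathcal Y$. If $m(X)\ne0$, then $q\not\equiv0$, and for some $c>0$,*
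$$u\ge c\,r^2(1+|x|)^{-3}.$$

*Proof.* By (6) and Kato's inequality, $v=(|\psi|-1)_+$ lies in $\mathcal Y$. Where $\psi\ne0$, equation (7) gives
$$|\psi|\operatorname{div}(r^{-1}d|\psi|)=r^{-1}\big(q-|d|\psi||^2\big)\ge0 .$$
Hence $\int_\Pi r^{-1}dv\cdot d(\zeta_jv)\le0$. By (8), $v=0$. So $|\psi|\le1$, and $|du|\le2|\nabla\psi|$ shows that $u\in\mathcal Y$.

Suppose $q\equiv0$. Then $|\psi|\equiv1$. Since $\psi=1$ on the axis, its argument has total change zero along each semicircle. Also $\bar\varphi\psi$ is real, and it is nonzero on large semicircles. So $m(X)=0$.

Now let $m(X)\ne0$. We use the five-dimensional lift known from the theory of vortex rings [N]. Regard $U=u/r^2\ge0$ as a function on $\mathbb R^4\times\mathbb R$, with $r$ the norm on $\mathbb R^4$. Then (7) becomes
$$-\Delta_{\mathbb R^5}U=2q/r^2\ge0\qquad(r>0).$$
A line is a polar set in $\mathbb R^5$, and a nonnegative superharmonic function extends superharmonically across a closed polar set [AG, §5.2]. The extension is not identically zero, so it is positive. By lower semicontinuity, $U\ge c>0$ on the closed unit ball. The minimum principle gives $U\ge c|x|^{-3}$ outside that ball. ∎

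The next decay estimate is of the type proved in [JT, Ch. IV]. We include the argument.

**Lemma 4.2.** *We have $|\varphi|\le1$, and there are $C,\kappa>0$ such that*
$$|f|+|\nabla\varphi|+w+\frac{|\beta|}r+\frac{|J|}r\le Ce^{-\kappa|x|}.$$

*Proof.* Work on $\mathbb R^3$, with $w=1-|\Phi|^2$, $G_j=D_j\Phi$ and $T_{ij}=F_{ij}\times\Phi$. Equations (1) and the Bianchi identity give
$$\begin{aligned}\Delta w&=\lambda|\Phi|^2w-2|G|^2,\\ \Delta_AG_j&=(\Phi\times G_j)\times\Phi+\lambda(\Phi\cdot G_j)\Phi-\tfrac\lambda2wG_j+2F_{ij}\times G_i,\\ \Delta_AF_{ij}&=\Phi\times T_{ij}+2G_i\times G_j+2F_{ki}\times F_{kj}.\end{aligned}$$
Since $w\to0$ at infinity and the first equation excludes a negative minimum, $w\ge0$.

Where $|\Phi|\ge\frac12$ we have $|F_{ki}\times F_{kj}|\le C|F||T|$. Also
$$\Delta_AT=\Delta_AF\times\Phi+2D_kF\times G_k-\tfrac\lambda2wT .$$
By Lemma 2.3 it follows that $\Delta_AT=T+o(1)(|T|+|G|)$ at infinity.

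Consequently $y=w^2+|G|^2+|T|^2$ satisfies $\Delta y\ge\mu y$ outside a large ball, where $\mu=\min(1,\lambda)$. Since $y\to0$, comparison with $Ce^{-\sqrt\mu|x|}$ shows that $y$ decays exponentially.

This gives exponential bounds for $w$, $\nabla\varphi$, $\beta/r$, $f|\varphi|$ and $\operatorname{Im}(\bar\varphi\nabla\psi)/r$. Because $F$ is bounded, we also have $|f|\le C$ and $|J|\le|\nabla\psi|\le Cr$. Finally,
$$|\varphi|^2J=\alpha\operatorname{Im}(\bar\varphi\nabla\psi)-\beta\operatorname{Re}(\bar\varphi\nabla\psi).$$
Since $|\alpha|\le1$ and $|\varphi|\to1$, the bounds for $f$ and $J/r$ follow after decreasing $\kappa$. ∎

## 5. Any two solutions bind

**Proposition 5.1.** *Let $X_1,X_2\in\mathcal C_n$ be smooth solutions of (1) with nonzero winding numbers $m_1,m_2$. Then*
$$e_n(m_1+m_2)<E(X_1)+E(X_2).$$

*Proof.* Translate $X_2$ by $L\mathbf e_3$, with $L$ large. Subscripts $1$ and $2$ denote the quantities of Section 4 for $X_1$ and for this translate. Define $X$ by (5) with
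$$a=a_1+a_2,\qquad\varphi=\varphi_1\varphi_2,\qquad\psi=\psi_1\psi_2 .$$

**Step 1: regularity across the axis.** The connection of $X$ is the sum of the two smooth connections and the term
$$nR_{n\theta}\big[(\psi_1-1)(\psi_2-1)\big]\,d\theta .$$
Each $\psi_i-1$ is smooth on $\overline\Pi$ and vanishes on the axis, so this term is locally Lipschitz on $\mathbb R^3$. The same holds for $\Phi$, because $\operatorname{Im}\varphi$ vanishes on the axis. Thus $X$ is an equivariant $H^1_{loc}$ pair, and its energy is given by (6).

We have
$$\nabla\varphi=\varphi_2\nabla\varphi_1+\varphi_1\nabla\varphi_2,\qquad\nabla\psi=\psi_2\nabla\psi_1+\psi_1\nabla\psi_2,\qquad\beta=\alpha_2\beta_1+\alpha_1\beta_2,$$
where each factor is differentiated with its own connection. In particular $D\Phi$ is bounded. Once we know that $E(X)<\infty$, it follows that $m(X)=\operatorname{wind}(\varphi_1\varphi_2)=m_1+m_2$.

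**Step 2: pointwise estimates.** Put $\epsilon(x)=e^{-\kappa|x|-\kappa|x-L\mathbf e_3|}$. Constants below do not depend on $L$. We have $f=f_1+f_2$, $|\varphi_i|\le1$ and $0\le w\le w_1+w_2$. So Lemma 4.2 gives
$$f^2+|\nabla\varphi|^2+\frac\lambda4w^2\le\sum_{i=1}^2\Big(f_i^2+|\nabla\varphi_i|^2+\frac\lambda4w_i^2\Big)+C\epsilon . \tag{9}$$
Since $|\alpha_i|\le|\psi_i|\le1$,
$$\beta^2\le|\psi_2|^2\beta_1^2+|\psi_1|^2\beta_2^2+Cr^2\epsilon .$$
Since $\bar\psi_i\nabla\psi_i=-\frac12du_i+iJ_i$,
$$|\nabla\psi|^2=|\psi_2|^2|\nabla\psi_1|^2+|\psi_1|^2|\nabla\psi_2|^2+\tfrac12du_1\cdot du_2+2J_1\cdot J_2 .$$
Adding these two relations and using $|J_1||J_2|\le Cr^2\epsilon$, we obtain
$$q\le q_1+q_2-u_2q_1-u_1q_2+\tfrac12du_1\cdot du_2+Cr^2\epsilon . \tag{10}$$

**Step 3: the interaction.** Test equation (7) for $u_1$ against $\zeta_ju_2$, and the equation for $u_2$ against $\zeta_ju_1$. By (8) and Lemma 4.1,
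$$b(L):=\int_\Pi\frac{u_2q_1}r=\frac12\int_\Pi\frac{du_1\cdot du_2}r=\int_\Pi\frac{u_1q_2}r .$$
So the three interaction terms in (10) contribute $-b-b+b=-b$. Also $\int_{\mathbb R^3}\epsilon\le Ce^{-\kappa L/2}$. Formulas (6), (9) and (10) now give
$$E(X)\le E(X_1)+E(X_2)-2\pi n^2\,b(L)+Ce^{-\kappa L/2}.$$

By Lemma 4.1 there is a fixed closed disc in $\Pi$ on which $q_1>0$, and $u_2\ge cL^{-3}$ on that disc. Since $u_2q_1\ge0$ everywhere, $b(L)\ge c'L^{-3}$ with $c'>0$. For large $L$ this exceeds the exponential error. ∎

## 6. Proof of Theorem 1

Write $e=e_n$. By Section 3, each $e(m)$ is finite, and $e(0)=0$ is attained by the pair $(0,\mathbf e_3)$.

Proposition 3.2 shows that along any sequence of bounded energy, $m(X_j)$ has a constant subsequence. This proves part 3.

Any minimizer for $e(m)$ is a weak solution of (1). This follows from symmetric criticality and the invariance of $m$ under compactly supported perturbations. By Lemma 2.3 the minimizer can be taken smooth, and (3) gives its charge. Proposition 5.1 therefore yields
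$$e(m_1+m_2)<e(m_1)+e(m_2)\quad\text{if }m_1,m_2\ne0\text{ and }e(m_1),e(m_2)\text{ are attained}. \tag{11}$$

It remains to show that every $e(m)$ is attained. Suppose not. By part 3 we can choose $m$ for which $e(m)$ is not attained and is least among all such values. Then $m\ne0$.

Apply Proposition 3.2 to a minimizing sequence and discard the limits of winding zero. We obtain $X^1,\dots,X^N$ with nonzero windings $m^l$ and positive energies, such that
$$\sum_lm^l=m,\qquad\sum_lE(X^l)\le e(m).$$
Here $N\ge2$, since $N=0$ contradicts $m\neq0$ and $N=1$ would give a minimizer. In particular $e(m^l)\le E(X^l)<e(m)$, so each $e(m^l)$ is attained.

Put $M_l=m^1+\dots+m^l$ and $E_l=E(X^1)+\dots+E(X^l)$. We claim that $e(M_l)\le E_l$, with strict inequality for $l\ge2$. This is clear for $l=1$. Suppose it holds for some $l<N$. Then $e(M_l)\le E_l<e(m)$, so $e(M_l)$ is attained.

- If $M_l\ne0$, then (11) gives $e(M_{l+1})<e(M_l)+e(m^{l+1})\le E_{l+1}$.
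- If $M_l=0$, then $e(M_{l+1})=e(m^{l+1})\le E(X^{l+1})<E_{l+1}$.

This proves the claim. For $l=N$ it gives $e(m)<E_N\le e(m)$, a contradiction. Part 1 follows, and part 2 is now (11).

For charge $k\ne0$, take $n=|k|$ and $m=1,3,5,\dots$, replacing $\Phi$ by $-\Phi$ when needed to fix the sign. For $k=0$, take $n=1$ and $m=2,4,6,\dots$. The energies tend to infinity, so infinitely many of these solutions are distinct modulo gauge transformations and Euclidean motions. ∎

## 7. Proof of Theorem 2

As in [BF], we first solve Gauss's law. Let $n=|k|$. For $X\in\mathcal C_n$ set
$$\mathcal H_X=\{\chi\in H^1_{loc}\cap L^6:\ \|\chi\|_X^2:=\|D\chi\|_2^2+\|\Phi\times\chi\|_2^2<\infty\}.$$
The inequalities of Kato and Sobolev give $\|\chi\|_6\le C\|\chi\|_X$, so $\mathcal H_X$ is a Hilbert space. The subspace $C_c^\infty$ is dense. Indeed, the derivative of a cutoff at radius $R$ contributes at most $C\|\chi\|_{L^6(|x|>R)}$, and compactly supported elements can be mollified.

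Define
$$P(X)=\max_{\chi\in\mathcal H_X}\Big(2\int D\Phi\cdot D\chi-\|\chi\|_X^2\Big).$$
Then $0\le P(X)\le\|D\Phi\|_2^2$. The maximizer is unique, hence equivariant. The reduced functional is
$$I(X)=\max_{\chi\in\mathcal H_X}\mathcal L\big(A,\Phi,\omega(\Phi-\chi)\big)=\big(E(X)-\omega^2\|D\Phi\|_2^2\big)+\omega^2P(X).$$
It is invariant under admissible gauge transformations and axial translations, and $(1-\omega^2)E\le I\le E$.

**Existence of a minimizer.** The functional $I$ is lower semicontinuous under the convergence of Corollary 2.2. For the bracketed term this holds because $\omega<1$. For $P$ it holds because $P$ is a supremum, over $\chi\in C_c^\infty$, of functionals that are continuous under that convergence.

Minimize $I$ over $\{X\in\mathcal C_n:m(X)\text{ odd}\}$ and apply Proposition 3.2 to a minimizing sequence. At least one of the limits has odd winding. By lower semicontinuity, that limit $X$ is a minimizer.

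**The equations.** Let $\chi$ be the maximizer for $X$ and put $\Psi=\omega(\Phi-\chi)$. Maximality says that $\mathcal L$ is stationary in $\Psi$, which is the third equation of (2).

Let $X_t=X+t\dot X$, with $\dot X\in C_c^\infty$ equivariant. The space $\mathcal H_{X_t}$ does not depend on $t$. The linear and quadratic forms defining $P(X_t)$ are polynomials in $t$ whose coefficients are bounded forms on $\mathcal H_X$. So the maximizer depends smoothly on $t$ near $0$, and stationarity in $\chi$ gives
$$0=\frac d{dt}\Big|_{t=0}I(X_t)=\frac d{dt}\Big|_{t=0}\mathcal L(X_t,\Psi).$$
Symmetric criticality gives the other two equations of (2).

The energy is finite and $\Psi-\omega\Phi\in L^6$. Lemma 2.3 gives smoothness and the behaviour at infinity. By (3) the magnetic charge is $\pm n$. Changing the signs of both $\Phi$ and $\Psi$ if needed, we make it equal to $k$.

**The electric charge.** Maximality gives $\int D\Phi\cdot D\chi=\|\chi\|_X^2$. Therefore
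$$4\pi\omega Q=\|D\Psi\|_2^2+\|\Phi\times\Psi\|_2^2 .$$
If this vanished, $\Psi$ would be parallel, of constant length $\omega$. On a large sphere, $\Psi/\omega$ would be homotopic to $\Phi/|\Phi|$ and would extend over the ball. This would force $k=0$. Hence $Q>0$. ∎

## 8. The electroweak theory

The static bosonic Weinberg–Salam energy is, after rescaling, the functional $E$ with $K=U(2)$ and $\Phi\in\mathbb C^2$. The gauge couplings $g,g'>0$, with $\tan\theta_W=g'/g$, fix the invariant inner product on $\mathfrak u(2)$.

The sphaleron of Klinkhamer and Manton [KM] is spherically symmetric in the limit $g'=0$, where Burzlaff [B] proved existence. For $g'>0$ it has only axial and parity symmetry, and it was constructed numerically in [KKB]. I know of no earlier existence proof in that case. Section 2 gives one directly.

**Theorem 3.** *For all $g,g',\lambda>0$, the static Weinberg–Salam equations have a smooth solution with $0<E<\infty$ and $\Phi(0)=0$ that has the axial and parity symmetries of the Klinkhamer–Manton sphaleron.*

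*Proof.* Let $\Gamma$ be generated by the rotations $R_\theta$ and the reflection $z\mapsto-z$. Let $\rho$ send them to $\operatorname{diag}(e^{i\theta},1)$ and $\operatorname{diag}(1,-1)$ respectively. The Klinkhamer–Manton matrix
$$U(x)=\frac1{|x|}\begin{pmatrix}x_3&x_1+ix_2\\-x_1+ix_2&x_3\end{pmatrix}$$
satisfies $U(\gamma x)=\rho(\gamma)U(x)\operatorname{diag}(\det\rho(\gamma)^{-1},1)$. So the pair
$$A=-\eta(|x|)\,dU\,U^{-1},\qquad\Phi=\eta(|x|)\,U\binom01$$
is equivariant, and its energy density has compact support.

By Corollary 2.2, $E$ attains its minimum over all equivariant pairs. By symmetric criticality and Lemma 2.3, the minimizer is a solution and can be taken smooth. Since $\rho(\Gamma)$ fixes no nonzero vector, $\Phi(0)=0$. Hence $E>0$. ∎

We make no claim about the Morse index of this solution.

## References

[AG] D. Armitage, S. Gardiner, *Classical Potential Theory*, Springer, 2001.

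[B] J. Burzlaff, A classical lump in SU(2) gauge theory with a Higgs doublet, Nucl. Phys. B 233 (1984).

[BF] V. Benci, D. Fortunato, Three dimensional vortices in Abelian gauge theories, arXiv preprint, November 2007.

[CFL] D. R. Cheng, D. Fadel, L. Lara, SU(2) Yang–Mills–Higgs functional with Higgs self-interaction on 3-manifolds, arXiv:2505.08076.

[HKK] B. Hartmann, B. Kleihaus, J. Kunz, Dyons with axial symmetry, arXiv:hep-th/0004108.

[JT] A. Jaffe, C. Taubes, *Vortices and Monopoles*, Birkhäuser, 1980.

[KKB] J. Kunz, B. Kleihaus, Y. Brihaye, Sphalerons at finite mixing angle, Phys. Rev. D 46 (1992), 3587–3600.

[KKS] B. Kleihaus, J. Kunz, Ya. Shnir, Monopole-antimonopole chains and vortex rings, arXiv:hep-th/0405169.

[KKT] B. Kleihaus, J. Kunz, D. H. Tchrakian, Interaction energy of 't Hooft–Polyakov monopoles, Mod. Phys. Lett. A 13 (1998), 2523–2530.

[KM] F. Klinkhamer, N. Manton, A saddle-point solution in the Weinberg–Salam theory, Phys. Rev. D 30 (1984), 2212.

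[L] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).

[N] W.-M. Ni, On the existence of global vortex rings, J. Analyse Math. 37 (1980).

[RR] C. Rebbi, P. Rossi, Multimonopole solutions in the Prasad–Sommerfield limit, Phys. Rev. D 22 (1980), 2010.

[ST] L. Sibner, J. Talvacchia, The existence of nonminimal solutions of the Yang–Mills–Higgs equations over $\mathbb R^3$ with arbitrary positive coupling constant, Comm. Math. Phys. 162 (1994), 333–351.

[SW] M. Schechter, R. Weder, A theorem on the existence of dyon solutions, Ann. Physics 132 (1981).

[T] C. Taubes, Min-max theory for the Yang–Mills–Higgs equations, Comm. Math. Phys. 97 (1985), 473–540; note and erratum, 122 (1989), 609–613.

[TFS] Yu. Tyupkin, V. Fateev, A. Shvarts, Particle-like solutions of the equations of gauge theories, Theoret. Math. Phys. 26 (1976).

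[U] K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982), 31–42.

[W] K. Wehrheim, *Uhlenbeck Compactness*, European Mathematical Society, 2004.

[WG] E. Weinberg, A. Guth, Nonexistence of spherically symmetric monopoles with multiple magnetic charge, Phys. Rev. D 14 (1976), 1660.
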